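\documentclass[12pt]{amsart}

\usepackage[margin=1.2in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\makeatletter
\let\c@equation\c@subsection
\makeatother
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newcommand{\againname}{}
\newtheorem*{againinner}{\againname}
\newenvironment{again}[2]
 {\renewcommand{\againname}{#1~\ref{#2}}\begin{againinner}}
 {\end{againinner}}

\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\calC}{\mathcal{C}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\bdy}{\partial}
\newcommand{\Proj}{{\sf M}}

\title{The complexity of distance in the curve graph}
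\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Suppose a closed surface is given together with a pair of curves.  We
prove that computing their distance in the curve graph is NP-complete.
We also prove that this distance can be estimated, to within a factor
of eight, in polynomial time.  Neither the factor nor the polynomial
depends on the genus.
\end{abstract}

\maketitle

\section{Introduction}

The curve graph $\calC(S)$ turns many questions about mapping classes
and three-manifolds into questions about distance.  As the graph is
locally infinite, it is not obvious that its metric $d_S$ can be
computed at all.  The first algorithm is due to
Leasure~\cite{Leasure}; others appear in~\cite{Shackleton, WebbTight,
BMM}.  Bell and Webb~\cite{BellWebb} give one that runs in polynomial
time once the surface is fixed.

We consider the problem with the surface as part of the input.
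Throughout, $S$ is closed, connected, oriented, and of genus $g \geq
2$.  It is given by a triangulation.  Curves are given by their normal
coordinates, written in binary.

\begin{again}{Theorem}{Thm:Hard}
It is NP-complete to decide, given $S$, curves $a$ and $b$, and an
integer $K$, whether $d_S(a,b) \leq K$.  Furthermore, for any fixed
$r$, it is NP-hard to compute $d_S(a,b)$ to within an additive error
of $g^r$.
\end{again}

Multiplicative errors behave very differently.

\begin{again}{Theorem}{Thm:Estimate}
There is a polynomial-time algorithm that, given $S$ and curves $a$
and $b$, returns an integer $D$ with $d_S(a,b) \leq D \leq 8\,d_S(a,b)$.
\end{again}

The closest earlier result is due to Baroni~\cite{Baroni}.  His
algorithm also runs in time polynomial in the genus, but its
multiplicative and additive errors depend on the genus.
Hamenst\"adt~\cite{Hamenstadt} gives a related estimate for distance,
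by counting filling pairs along a Teichm\"uller geodesic.

Here are two consequences.  The first concerns the stable translation
length $\ell(f)$ of a mapping class acting on $\calC(S)$.

\begin{again}{Corollary}{Cor:Translation}
Suppose $S$ is given together with a product $f$ of Dehn twists.
Computing $\ell(f)$ is NP-hard.  A number between $\ell(f)$ and
$9\,\ell(f)$ can be computed in polynomial time.
\end{again}

The second concerns Hempel's distance for Heegaard
splittings~\cite{Hempel}.  Masur and Schleimer~\cite{MasurSchleimer}
give an algorithm that computes it up to an additive error depending
only on the genus.

\begin{again}{Corollary}{Cor:Hempel}
For any fixed $r$, it is NP-hard to compute the distance of a Heegaard
splitting, from a Heegaard diagram, to within an additive error of
$g^r$.
\end{again}

We do not treat surfaces with boundary.  We also leave open the best
factor in Theorem~\ref{Thm:Estimate}, and the complexity of deciding
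whether $d_S(a,b) \leq K$ for a fixed $K \geq 3$.

All of the hardness results come from one construction.

\begin{again}{Proposition}{Prop:Gap}
Suppose $\Phi$ is a Boolean formula in conjunctive normal form.  In
polynomial time we can construct a surface $S$, a curve $w$, a
positive integer $k$, and a product of Dehn twists $f$ so that the
following hold for all $N \geq 1$.
\begin{itemize}
\item If $\Phi$ is satisfiable then $d_S(w, f^N w) = Nk + 1$.
\item If not, then $d_S(w, f^N w) \geq N(k+1) + 1$.
\end{itemize}
\end{again}

In outline, large subsurface projections force every geodesic from $w$
to $f(w)$ to visit a prescribed sequence of subsurfaces.  This way of
steering geodesics is used by Ido, Jang, and Kobayashi~\cite{IJK} and
by Birman and Menasco~\cite{BirmanMenasco}.  Our subsurfaces are
thickened graphs.  So a path of the least conceivable length amounts
to a choice of one cycle in each graph, with consecutive cycles
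disjoint.  We use long cycles to record truth assignments.  The
difficulty is that a graph with many long cycles also has short ones,
and these record almost nothing.  We rule them out inductively,
starting from a single cycle and allowing only a little choice at each
step.

Theorem~\ref{Thm:Estimate} comes from counting nested half-spaces.
Gadre and Schleimer~\cite{GadreSchleimer} prove that the curves not
carried by a train track form a quasi-convex set, and they compare the
carried curves to a half-space.  Their proof rests on a dichotomy.
Either an observation of Masur and Minsky~\cite{MM1} shows that all
neighbors of a carried curve are carried, or the failure of its
hypothesis produces a useful curve nearby.  We prove a dichotomy of
the same kind, sharp enough to measure distance.

Fix curves $a$ and $b$.  To an arc $\alpha \subset a$ we associate the
set $\calH(\alpha)$ of curves that follow $b$ from one visit to
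$\alpha$ until the next.  A subarc $\alpha' \subset \alpha$ is
\emph{deep} or \emph{shallow}, according to a test given in
Definition~\ref{Def:Deep}.  If it is deep then $\calH(\alpha)$
contains all neighbors of $\calH(\alpha')$.  If it is shallow then
curves built from $\alpha$ and from $\alpha'$ are close in $\calC(S)$.
A \emph{ladder} is a sequence of nested arcs, each only just deep in
its predecessor, continued for as long as the test allows.  See
Definition~\ref{Def:Ladder}.

\begin{again}{Proposition}{Prop:Ladder}
Suppose $a$ and $b$ have a ladder of length $m$.  Then
\[ m + 2 \leq d_S(a,b) \leq 8m + 8. \]
\end{again}

The proof is elementary and does not use the hyperbolicity of
$\calC(S)$.  Proposition~\ref{Prop:Find} finds a ladder in polynomial
time.

\section{Background}

We collect the definitions and the known results that we use.

\subsection{The curve graph}

A \emph{curve} is a simple closed curve in $S$ that does not bound a
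disk.  The vertices of $\calC(S)$ are the isotopy classes of curves.
Distinct vertices are adjacent when their geometric intersection
number is zero.  If $i(a,b) > 0$ then, by~\cite[Lemma~2.1]{Hempel},
\begin{equation}
\label{Eqn:Log}
d_S(a,b) \leq 2 \log_2 i(a,b) + 2.
\end{equation}

Suppose $a$ and $b$ are in minimal position.  Then a lift of $a$ and a
lift of $b$ meet at most once in the universal
cover~\cite[Section~1.2]{FarbMargalit}.  So an embedded loop made of
one subarc of $a$ and one subarc of $b$ does not bound a disk.  Such
loops are the \emph{bicorns} of Przytycki and
Sisto~\cite{PrzytyckiSisto}; see also~\cite{HPW}.

A subcomplex of $S$ \emph{fills} if it meets every curve.  A connected
subcomplex fills exactly when its complementary regions are disks;
equivalently, when its regular neighborhood has genus $g$.

The second part of the next lemma is a special case of the bounds used
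by Aougab~\cite{Aougab} and Bowditch~\cite{Bowditch} to prove uniform
hyperbolicity.  We include a proof to fix the constants.

\begin{lemma}
\label{Lem:Small}
Suppose $c$ and $y$ are curves.
\begin{enumerate}
\item
If both lie in a connected graph $K \subset S$ with $\chi(K) \geq
2-2g$, then $d_S(c,y) \leq 2$.  In particular $d_S(c,y) \leq 2$
whenever $i(c,y) \leq 2g-2$.
\item
If $i(c,y) \leq 4g+2$ then $d_S(c,y) \leq 4$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $K$ fills then $\chi(S) \geq \chi(K) + 1$.  This proves (1).

For (2), put the curves in minimal position and set $q = i(c,y)$.  We
may assume $q \geq 2g-1$.  Pick an arc $\eta \subset y$ containing
exactly $2g-1$ points of $c$.  These cut $c$ into $2g-1$ arcs.  One of
the arcs has at most $q/(2g-1) - 1$ points of $y$ in its interior.
Close it up along $\eta$ to get a bicorn $c'$.  Applying (1) to $\eta
\cup c$ gives $d_S(c,c') \leq 2$.  Also $i(c',y) \leq q/(2g-1)$.  If
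$g \geq 3$ then $i(c',y) \leq 2$.  If $g = 2$ then $i(c',y) \leq 3$,
while a filling pair in genus two meets at least four
times~\cite{AougabHuang}.  In both cases $d_S(c',y) \leq 2$.
\end{proof}

We need one consequence of the existence of efficient geodesics.

\begin{theorem}
\label{Thm:Efficient}
\cite[Theorem~1.1]{BMM}
Suppose $a$ and $b$ are in minimal position and $d = d_S(a,b) \geq 3$.
Then there is a curve $x$, disjoint from $a$, so that $d_S(x,b) = d-1$
and $x$ meets each component of $b - a$ at most $d-1$ times. \qed
\end{theorem}

\subsection{Subsurface projection}

Suppose $Z$ is a connected, proper, essential subsurface of $S$ having
positive genus.  A curve \emph{cuts} $Z$ if it cannot be isotoped off
of $Z$.  Such a curve has a projection to $\calC(Z)$; see~\cite{MM2}.
We write $d_Z(x,y)$ for the diameter of the union of the projections
of $x$ and $y$.

\begin{theorem}
\label{Thm:Projection}
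The following hold, in every genus, with $\Proj = 100$.
\begin{enumerate}
\item
If $x$ and $y$ cut $Z$ and $i(x,y) = 0$, then $d_Z(x,y) \leq \Proj$.
\item
Suppose $\bdy Z$ cuts $Z'$, $\bdy Z'$ cuts $Z$, and $x$ cuts both.  If
$d_Z(x, \bdy Z') > \Proj$ then $d_{Z'}(x, \bdy Z) \leq \Proj$.
\item
If $x$ and $y$ cut $Z$ and $d_Z(x,y) > \Proj$, then every geodesic
from $x$ to $y$ has a vertex that does not cut $Z$. \qed
\end{enumerate}
\end{theorem}

The first part is due to Masur and Minsky~\cite{MM2}.  The second is
Behrstock's inequality~\cite{Behrstock}, with Leininger's uniform
constant~\cite{Mangahas}.  The third is the bounded geodesic image
theorem~\cite{MM2}, with Webb's uniform constant~\cite{WebbBGI}.

\subsection{Translation length}

The \emph{stable translation length} of a mapping class $f$ is
$\ell(f) = \lim d_S(x, f^n x)/n$.  By subadditivity $d_S(x, f^n x)
\geq n \ell(f)$ for all $x$ and $n$.  If $f$ is periodic or reducible
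then $\ell(f) = 0$.

\begin{theorem}
\label{Thm:GadreTsai}
\cite{GadreTsai}
Suppose $Z$ is a compact, connected, oriented surface of positive
genus with $\chi(Z) \leq -2$.  Then every pseudo-Anosov map of $Z$ has
stable translation length at least $1/(200 \chi(Z)^2)$ on $\calC(Z)$.
\qed
\end{theorem}

\subsection{Algorithms}
\label{Sec:Algorithms}

The \emph{weight} $|x|$ of a curve is the number of times it crosses
the one-skeleton.  The size of an input is the number of triangles
plus the number of binary digits.  A product of Dehn twists is given
as a list of normal curves and signs.  Each of the following tasks
takes polynomial time.

\begin{enumerate}
\item[(A)]
Suppose we are given isometries between subintervals of $\{1, \ldots,
n\}$, with all endpoints in binary.  We can count the classes of the
equivalence relation they generate.  We can also count the points of a
given interval that lie in the class of a given point.  These are the
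orbit counting algorithm of Agol, Hass, and Thurston and its weighted
version~\cite{AHT}.

\item[(B)]
We can decide whether normal coordinates describe a curve, and whether
two curves $a$ and $b$ are isotopic.  We can put $a$ and $b$ in
minimal position, and so compute $i(a,b)$.  See
Lackenby~\cite{Lackenby}.  After a subdivision, minimal position is
recorded by a \emph{diagram}.  This is a cell structure on $S$, of
polynomial size, having $a$ in its one-skeleton.  The curve $b$ is
transverse to the one-skeleton, and is listed as polynomially many
families of parallel arcs in the two-cells, with multiplicities in
binary.

\item[(C)]
We can apply a Dehn twist about a normal curve $c$ to a normal curve
$x$~\cite{SSS}.  Here the vertices are treated as punctures.  The
result has weight at most $|x|(1 + |c|^2)$.  So the number of digits
grows additively, and we can apply a product of Dehn twists in
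polynomial time.

\item[(D)]
We can cut a triangulated surface into the standard polygon, along a
canonical system of loops~\cite{LPVV} and arcs running to any boundary
components.  Thus curves drawn in the standard model, with
polynomially many segments, can be copied into the given surface.
\end{enumerate}

\begin{lemma}
\label{Lem:Push}
Suppose $Z \subset S$ is a subcomplex and is a connected, proper,
essential subsurface of positive genus with $\chi(Z) \leq -2$.  In
time polynomial in $K$ and the size of $S$, we can find a product of
Dehn twists $\psi$, supported in $Z$, so that $d_Z(x, \psi x) \geq K$
for all $x$ cutting $Z$.
\end{lemma}

\begin{proof}
Using (D), draw a pants decomposition $A$ of $Z$ and a multicurve $B$
having intersection number two with each curve of $A$.  These fill
$Z$.  So $T_A T_B^{-1}$ is pseudo-Anosov on $Z$~\cite{Penner}.  Raise
it to the power $200 K \chi(Z)^2$ and apply
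Theorem~\ref{Thm:GadreTsai}.
\end{proof}

\section{Proofs of the main theorems}

In this section we assume Propositions~\ref{Prop:Gap},
\ref{Prop:Ladder}, and~\ref{Prop:Find}.

\begin{theorem}
\label{Thm:Hard}
It is NP-complete to decide, given $S$, curves $a$ and $b$, and an
integer $K$, whether $d_S(a,b) \leq K$.  Furthermore, for any fixed
$r$, it is NP-hard to compute $d_S(a,b)$ to within an additive error
of $g^r$.
\end{theorem}

\begin{proof}
Given a formula $\Phi$, take $S$, $w$, $k$, and $f$ from
Proposition~\ref{Prop:Gap}.  By (C) we can compute $f^N w$ in time
polynomial in $N$ and the size of $\Phi$.  The formula is satisfiable
exactly when $d_S(w, fw) \leq k+1$.  So the decision problem is
NP-hard.  The genus of $S$ does not depend on $N$.  Taking $N = \lceil
2g^r \rceil + 1$ proves the second statement.

For membership in NP, it suffices to find a geodesic whose vertices
have polynomially many digits.  This is because its length $d =
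d_S(a,b)$ is polynomially bounded by~\eqref{Eqn:Log}, and a path can
be checked using~(B).

Suppose $d \geq 2$ and set $W = |a| + |b|$.  Put $a$ and $b$ in
minimal position by exchanging the sides of innermost bigons.  This
does not change the total weight $W$.  If $d = 2$ then some boundary
component $x$ of a neighborhood of $a \cup b$ is essential, and $|x|
\leq 2W$.  If $d \geq 3$, take $x$ from Theorem~\ref{Thm:Efficient}.
Then $b$ cuts $x$ into at most $d \cdot i(a,b)$ arcs.  Each lies in a
disk of $S - (a \cup b)$.  Push these arcs into collars of the
boundaries of the disks, so that each has weight at most $2W$.  In
either case
\[
i(x,b) \leq d \cdot i(a,b) \qquad \mbox{and} \qquad
|x| \leq 2d \cdot i(a,b) \, \big(|a| + |b|\big).
\]
Repeating this gives a geodesic $a = x_0, \ldots, x_d = b$ with
$i(x_j, b) \leq d^j \, i(a,b)$.  Thus $\log (|x_j| + |b|)$ grows by a
polynomially bounded amount at each of the $d$ steps.  Normalizing a
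curve does not increase its weight, so we are done.
\end{proof}

\begin{theorem}
\label{Thm:Estimate}
There is a polynomial-time algorithm that, given $S$ and curves $a$
and $b$, returns an integer $D$ with $d_S(a,b) \leq D \leq 8\,d_S(a,b)$.
\end{theorem}

\begin{proof}
If $i(a,b) = 0$ then (B) gives the exact distance.  Otherwise, use (B)
to find a diagram and Proposition~\ref{Prop:Find} to find a ladder, of
length $m$ say.  Return $D = 8m+8$ and apply
Proposition~\ref{Prop:Ladder}.
\end{proof}

\begin{corollary}
\label{Cor:Translation}
Suppose $S$ is given together with a product $f$ of Dehn twists.
Computing $\ell(f)$ is NP-hard.  A number between $\ell(f)$ and
$9\,\ell(f)$ can be computed in polynomial time.
\end{corollary}

\begin{proof}
The map in Proposition~\ref{Prop:Gap} has $\ell(f) = k$ if $\Phi$ is
satisfiable, and $\ell(f) \geq k+1$ if not.  This gives the first
claim.

For the second we follow the strategy of~\cite{BellWebb, Baroni}.  The
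graph $\calC(S)$ satisfies Gromov's four-point condition with a
constant $\delta$ that is independent of $g$~\cite{Aougab, Bowditch,
HPW}.  So, for any curve $a$ and mapping class $h$, we have the
standard inequality $d_S(a, h^2 a) \leq d_S(a, ha) + \ell(h) +
2\delta$; see~\cite[Chapter~9]{CDP}.  For $n = 2^j$, induction gives
\[
n \ell(f) \leq d_S(a, f^n a) \leq n \ell(f) + d_S(a, fa) + 2 \delta j.
\]
Take $a$ of polynomial weight and set $\epsilon = 1/(200\chi(S)^2)$.
By~\eqref{Eqn:Log} we can choose a polynomially bounded $n$ with
$8(d_S(a,fa) + 2\delta j) < n \epsilon$.  Let $D$ be the output of
Theorem~\ref{Thm:Estimate} for $a$ and $f^n a$.  Then
\[ \ell(f) \leq D/n < 8\,\ell(f) + \epsilon. \]
By Theorem~\ref{Thm:GadreTsai}, either $\ell(f) = 0$ or $\ell(f) \geq
\epsilon$.  So we return zero if $D/n < \epsilon$, and return $D/n$
otherwise.
\end{proof}

For a handlebody $V$ with boundary $S$, let $\calD(V)$ be the set of
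curves bounding disks in $V$.  The \emph{distance} of a Heegaard
splitting $V \cup_S V'$ is $d_S(\calD(V), \calD(V'))$.  A Heegaard
diagram is given by the normal coordinates of a cut system for each
side.

\begin{corollary}
\label{Cor:Hempel}
For any fixed $r$, it is NP-hard to compute the distance of a Heegaard
splitting, from a Heegaard diagram, to within an additive error of
$g^r$.
\end{corollary}

\begin{proof}
Take $S$, $w$, $k$, and $f$ from Proposition~\ref{Prop:Gap}.  Using
(D), identify $S$ with the boundary of a standard handlebody $V$, a
boundary connected sum of solid tori.  Band together one
$(3,1)$--curve from each solid torus, to get a curve $u$ representing
$x_1^3 x_2^3 \cdots x_g^3$ in $\pi_1(V)$.  The Whitehead graph of this
word is connected and has no cut vertex.  So the word lies in no
proper free factor~\cite{Stallings}, and $u$ meets every curve of
$\calD(V)$.  Since $u$ is non-zero in $H_1(V; \ZZ/2)$, it is
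non-separating and is not the core of the vertical boundary of an
$I$--bundle structure on $V$.  Let $Z$ be the complement of a
neighborhood of $u$.  Under these hypotheses Li~\cite[Theorem~1.1]{Li}
proves that the projection of $\calD(V)$ to $\calC(Z)$ has diameter at
most $12$.

Fix $N \geq 1$.  Set $u' = f^N u$ and $Z' = f^N Z$.  Since $\ell(f) >
0$ we have $u' \neq u$.  Note that $u$ is the only curve that does not
cut $Z$.  Fix a standard meridian $\mu \in \calD(V)$.  The
logarithmic bound~\eqref{Eqn:Log} also holds in $\calC(Z)$.  So
$d_Z(\mu, f^{\pm N} u)$ is polynomially bounded.  Thus
Lemma~\ref{Lem:Push} gives, in polynomial time, a map $\psi$ supported
in $Z$ with
\[
d_Z(x, f^{\pm N} u) > 3\Proj \quad \mbox{for all } x \in \calD(\psi V).
\]
Consider the splitting with sides $\psi V$ and $f^N \psi V$.  Suppose
$x$ and $x'$ bound disks on the respective sides.  Then $d_Z(x,u') >
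3\Proj$ and $d_{Z'}(x',u) > 3\Proj$.  In particular $x' \neq u$.
Theorem~\ref{Thm:Projection}(2) gives $d_Z(x',u') \leq \Proj$, and so
$d_Z(x,x') > \Proj$.  Applying Theorem~\ref{Thm:Projection}(3) twice,
every geodesic from $x$ to $x'$ passes through $u$ and then through
$u'$.  So the splitting has distance $d_S(u,u') + 2\,d_S(u,\calD(V))$.

This differs from $d_S(w, f^N w)$ by at most $2\,d_S(u,w) +
2\,d_S(u,\mu)$.  That error is polynomially bounded and does not
depend on $N$.  So, for a polynomially large $N$, any estimate within
$g^r$ decides whether $\Phi$ is satisfiable.
\end{proof}

\section{Necklaces}
\label{Sec:Necklaces}

As a first step towards Proposition~\ref{Prop:Gap}, we translate
satisfiability into a question about cycles in graphs.

Suppose $\Phi$ has $n \geq 2$ variables and $q$ non-empty clauses.  An
\emph{assignment} is a vector $s \in \{0,1\}^n$.  We write a program
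with $n+q$ \emph{instructions}.  Each instruction is a list of
\emph{options}.
\begin{itemize}
\item
For $i \leq n$, the $i^{\rm th}$ instruction has the two options ``set
$s_i$ to $0$'' and ``set $s_i$ to $1$''.
\item
After these there is one instruction for each clause.  It has an
option ``test that $s_i = \epsilon$'' for each literal in the clause.
Here $i$ is the variable of the literal, and $\epsilon$ is the value
that makes the literal true.
\end{itemize}
To run the program, start with $s = 0$ and carry out one option from
each instruction in turn.  There is a run passing all of its tests
exactly when $\Phi$ is satisfiable.

The \emph{necklace} is the graph with vertex set $\ZZ/n$ having, for
each $i = 1, \ldots, n$, two edges $e(i,0)$ and $e(i,1)$ from $i-1$ to
$i$.  An assignment $s$ gives the cycle $C(s)$ with edges $e(i,s_i)$.

Set $k = 2(n+q)+1$.  We define disjoint connected graphs $R_1, \ldots,
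R_k$.  The graph $R_1$ is a copy of $C(0)$.  For $p \geq 1$ the graph
$R_{2p+1}$ is a copy of the necklace.  To build $R_{2p}$, take one
copy of the necklace for each option of the $p^{\rm th}$ instruction.
If the option is ``test that $s_i = \epsilon$'', delete $e(i,
1-\epsilon)$ from its copy.  Now glue the copies together at the
vertex $0$.  All edges keep their names.

We next declare certain edges of $R_j$ to be in \emph{conflict} with
certain edges of $R_{j+1}$.
\begin{itemize}
\item
Suppose an edge named $e(i,0)$ or $e(i,1)$ lies in the part of
$R_{2p}$ belonging to the option ``set $s_i$ to $\epsilon$''.  Its
only conflict in $R_{2p+1}$ is with $e(i, 1-\epsilon)$.
\item
Any other edge of $R_j$, named $e(i,\epsilon)$ say, conflicts with
exactly those edges of $R_{j+1}$ that are named $e(i, 1-\epsilon)$.
\end{itemize}

\begin{lemma}
\label{Lem:Necklace}
The formula $\Phi$ is satisfiable if and only if there are embedded
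cycles $c_j \subset R_j$ so that no edge of $c_j$ conflicts with an
edge of $c_{j+1}$, for $j = 1, \ldots, k-1$.
\end{lemma}

\begin{proof}
The only choice for $c_1$ is $C(0)$.  Suppose that $c_{2p-1} = C(s)$.
The edges of $R_{2p}$ that do not conflict with it are those named
$e(i,s_i)$.  An embedded cycle of $R_{2p}$ lies in the copy belonging
to a single option.  So the choices for $c_{2p}$ are the copies of
$C(s)$.  There is one of these for each option, except for the tests
that $s$ fails.

Fix such a choice, and let $s'$ be the result of carrying out that
option on $s$.  The edges of $R_{2p+1}$ that do not conflict with
$c_{2p}$ are exactly those of $C(s')$.  So $C(s')$ is the only choice
for $c_{2p+1}$.  By induction, sequences of cycles without conflicts
correspond to runs of the program passing all of their tests.
\end{proof}

\section{Steering geodesics}

We now place the graphs $R_j$ in a surface and force geodesics to
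visit them in order.

For each pair of edges in conflict, choose an interior point on each
and identify the two points.  All of the chosen points should be
distinct.  This turns $\bigcup R_j$ into a connected graph $\Gamma$.
Thicken $\Gamma$ to an oriented surface $F$ so that, at each new
vertex, the two edges cross.  At the old vertices any cyclic order
will do.  Let $G$ be a connected, oriented surface of genus two having
as many boundary components as $F$.  Glue the two together to get $S =
F \cup G$.  Fix a curve $w \subset G$ that does not separate $G$.  We
can triangulate $S$, compatibly with all of this, in polynomial time.

From here on we read the index of $R_j$ modulo $k$.  There are no
conflicts between $R_k$ and $R_1$, so these are disjoint in $S$.  Let
$X_j \subset F$ be a thin regular neighborhood of $R_j$, and let $Y_j$
be the closure of $S - X_j$.  The set $S - \Gamma$ is connected and is
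dense in $S - R_j$.  Thus $Y_j$ is connected.  It contains $G$, so it
has genus at least two and is cut by $w$.  A curve fails to cut $Y_j$
exactly when it is isotopic into $X_j$.

Any curve $y \subset X_j$ is homotopic to a cyclically reduced edge
loop in $R_j$.  We call the image of this loop the \emph{support} of
$y$.  The support contains an embedded cycle.  Conversely, every
embedded cycle of $R_j$ is a curve in $X_j$.

\begin{lemma}
\label{Lem:Cross}
Suppose $y \subset X_j$ and $y' \subset X_{j+1}$ are curves.  Then $y$
and $y'$ are not isotopic.  If their supports contain a pair of edges
in conflict, then $i(y,y') > 0$.
\end{lemma}

\begin{proof}
Choose a hyperbolic metric on $S$ making $\bdy F$ geodesic.  The
geodesic representative of an essential loop in $F$ lies in $F$, and
is homotopic to the loop inside of $F$.  The reduced loops for $y$ and
$y'$ share no edge of $\Gamma$.  So they have distinct geodesic
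representatives.

Now suppose there is a conflict.  The universal cover of $F$ is a
convex subset of the hyperbolic plane, and it thickens a tree covering
$\Gamma$.  The two reduced loops have lifts which are lines in this
tree, and which cross at a vertex.  The lines share no edge, so they
meet nowhere else.  Thus their endpoints are linked at infinity, and
the corresponding geodesics cross.
\end{proof}

\begin{proposition}
\label{Prop:Gap}
Suppose $\Phi$ is a Boolean formula in conjunctive normal form.  In
polynomial time we can construct a surface $S$, a curve $w$, a
positive integer $k$, and a product of Dehn twists $f$ so that the
following hold for all $N \geq 1$.
\begin{itemize}
\item If $\Phi$ is satisfiable then $d_S(w, f^N w) = Nk + 1$.
\item If not, then $d_S(w, f^N w) \geq N(k+1) + 1$.
\end{itemize}
\end{proposition}

\begin{proof}
Take $S$, $w$, and $k$ as above.  Lemma~\ref{Lem:Push} gives maps
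$f_j$, supported in $Y_j$, with $d_{Y_j}(w, f_j w) \geq 6\Proj$.  Set
$f = f_1 f_2 \cdots f_k$.

Fix $N$ and set $L = Nk$.  Define $h_j = f_1 f_2 \cdots f_j$, reading
the indices of the factors modulo $k$.  So $h_0$ is the identity and
$h_L = f^N$.  Set $w_j = h_j(w)$.  For $1 \leq j \leq L$, set $Z_j =
h_j(Y_j)$ and write $d_j$ for $d_{Z_j}$.  Let $\calX_j$ be the set of
curves isotopic into $h_j(X_j)$; these are the curves that do not cut
$Z_j$.  Also set $\calX_0 = \{w_0\}$ and $\calX_{L+1} = \{w_L\}$.

The map $f_{j+1}$ is the identity on $X_{j+1}$.  So $h_j$ and
$h_{j+1}$ agree there.  Together with Lemma~\ref{Lem:Cross} this gives
the following.
\begin{itemize}
\item
For $0 \leq j \leq L$, the sets $\calX_j$ and $\calX_{j+1}$ are
disjoint.  No curve in either set crosses $w_j$.
\item
For $1 \leq j \leq L$, both $w_{j-1}$ and $w_j$ cut $Z_j$, and
$d_j(w_{j-1}, w_j) \geq 6\Proj$.
\end{itemize}

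Suppose $x \in \calX_i$ and $i < j \leq L$.  We claim that $x$ cuts
$Z_j$ and that $d_j(x, w_{j-1}) \leq 2\Proj$.  For $j = i+1$ this
follows from Theorem~\ref{Thm:Projection}(1).  Suppose that it holds
for some $j < L$.  Then $d_j(x, w_j) \geq 4\Proj$.  So $d_j(x,z) \geq
3\Proj$ for every $z \in \calX_{j+1}$.  In particular $x$ is not in
$\calX_{j+1}$, so it cuts $Z_{j+1}$.  The components of $\bdy Z_{j+1}$
lie in $\calX_{j+1}$.  Thus Theorem~\ref{Thm:Projection}(2) gives
$d_{j+1}(x, \bdy Z_j) \leq \Proj$.  Since $w_j$ is disjoint from $\bdy
Z_j$ we find $d_{j+1}(x, w_j) \leq 2\Proj$.  This proves the claim.

The same argument, run backwards, shows that $w_L$ cuts every $Z_j$
and that $d_j(w_j, w_L) \leq 2\Proj$.  Thus $d_j(x, w_L) > \Proj$ for
all $x \in \calX_{j-1}$.  By Theorem~\ref{Thm:Projection}(3), every
geodesic from such an $x$ to $w_L$ meets $\calX_j$.  So every geodesic
from $w_0$ to $w_L$ visits $\calX_1, \ldots, \calX_L$ in order.  That
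is,
\[
d_S(w_0, w_L) = \min \Big\{ \sum_{j=0}^{L} d_S(x_j, x_{j+1})
   \;\Big|\; x_j \in \calX_j \Big\}.
\]
The first and last terms of any such sum equal one, and all terms are
positive.  For $1 \leq j \leq L$ write $x_j = h_j(y_j)$ with $y_j
\subset X_j$.  Then $d_S(x_j, x_{j+1}) = d_S(y_j, y_{j+1})$ for $1
\leq j < L$.

Suppose $\Phi$ is satisfiable.  Take the $y_j$ to be the cycles of
Lemma~\ref{Lem:Necklace}, repeated $N$ times.  Consecutive cycles are
disjoint, so the sum is $L+1$.

Suppose $\Phi$ is not satisfiable.  Take any curves $y_j \subset X_j$,
and pick an embedded cycle in the support of each.  By
Lemma~\ref{Lem:Necklace} there is a conflict within each of the $N$
blocks of $k$ consecutive cycles.  By Lemma~\ref{Lem:Cross} each block
therefore contains a term that is at least two.  So the sum is at
least $L + 1 + N$.
\end{proof}

\section{Nesting and closing}

Here we prove Proposition~\ref{Prop:Ladder}.  Fix curves $a$ and $b$
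in minimal position, with $n = i(a,b) \geq 1$.  Choose closed arcs
\[ \alpha_1 \subset \alpha_2 \subset \cdots \subset \alpha_n \subset a, \]
all with the same initial point, so that $\alpha_t$ contains exactly
$t$ points of $b$.  These points should lie in the interior of
$\alpha_t$.

\subsection{Return arcs}

A \emph{return arc} of $\alpha_t$ is the closure of a component of $b
- \alpha_t$.  Its endpoints are distinct unless $t = 1$, when the only
return arc is $b$ itself.  Closing up a return arc along $\alpha_t$
gives a curve, called its \emph{loop}.

Suppose $s \leq t$ and $\beta$ is a return arc of $\alpha_s$.  Then
$\beta$ is a union of return arcs of $\alpha_t$.  A \emph{gap} is the
closure of a component of $\alpha_t - \beta$ that contains no endpoint
of $\alpha_t$.  A \emph{region} is a component of $S - (\alpha_t \cup
\beta)$.  A region is a \emph{rectangle} if it is a disk whose
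boundary runs over a gap, a return arc of $\alpha_t$, a gap, and a
return arc of $\alpha_t$.  We call these two return arcs the
\emph{sides} of the rectangle.

Two return arcs of $\alpha_t$ are \emph{parallel} if they are equal or
are connected by a chain of rectangles of $\alpha_t \cup b$,
consecutive rectangles sharing a side.

\begin{definition}
\label{Def:Deep}
Suppose $s \leq t$ and $\beta$ is a return arc of $\alpha_s$.  Let
$N_t(\beta)$ be the union of $\beta$ and the closures of all
rectangles of $\alpha_t \cup \beta$.
\begin{itemize}
\item
We say $\alpha_s$ is \emph{deep} in $\alpha_t$ if every return arc of
$\alpha_s$ is parallel to some $\beta$ for which $N_t(\beta)$ fills.
\item
We say $\alpha_s$ is \emph{shallow} in $\alpha_t$ if it has a return
arc $\beta$ for which $N_t(\beta)$ does not fill.
\end{itemize}
\end{definition}

At least one of the two always holds.  Also, $\alpha_t$ is shallow in
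itself.  One should picture $N_t(\beta)$ as the tie neighborhood of a
train track carrying $\beta$.  Then filling corresponds to the track
being large.

\begin{definition}
\label{Def:Ladder}
A \emph{ladder} of \emph{length} $m \geq 0$ is a sequence $n = t_0 >
t_1 > \cdots > t_m \geq 1$ so that
\begin{itemize}
\item
if $t = t_j$ and $s = t_{j+1}$, then $\alpha_s$ is deep in $\alpha_t$
while $\alpha_{s+1}$ is shallow in $\alpha_t$, and
\item
$\alpha_1$ is shallow in $\alpha_{t_m}$.
\end{itemize}
\end{definition}

\subsection{Deep arcs}

Let $\calH(\alpha_t)$ be the set of vertices of $\calC(S)$ having a
representative that is in minimal position with $a$ and that contains
a return arc of $\alpha_t$.  Note that $b \in \calH(\alpha_t)$.  Also,
every $x \in \calH(\alpha_t)$ has $i(x,a) > 0$.

\begin{lemma}
\label{Lem:Slide}
Suppose $Q$ is a rectangle of $\alpha_t \cup \beta$.  Then every
component of $a \cap Q$ connects the two sides of $Q$.  Suppose $\xi$
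is an arc crossing $Q$ from one gap to the other and meeting each
component of $a \cap Q$ once, transversely.  Then there is an ambient
isotopy, preserving $a$, that takes $\xi$ to either chosen side of
$Q$.
\end{lemma}

\begin{proof}
The gaps contain no endpoint of $\alpha_t$.  So a component of $a \cap
Q$ has both of its ends on the sides.  It cannot return to the same
side, as $a$ and $b$ are in minimal position.

The two gaps of $Q$ are distinct.  Otherwise, as $S$ is oriented, each
side of $Q$ would be a closed curve.  But a closed return arc occurs
only when $t = 1$, and then there are no gaps.

Now sweep $\xi$ across $Q$ to the chosen side, keeping it transverse
to $a$ and keeping its endpoints in the gaps.  Distinct gaps have
disjoint interiors, and the chosen side has distinct endpoints.  So
the arc is embedded in $S$ at all times.  The sweep therefore extends
to an ambient isotopy preserving $a$.
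\end{proof}

The next lemma plays the role of the nesting lemma of Masur and
Minsky~\cite{MM1}.

\begin{lemma}
\label{Lem:Nest}
Suppose $\alpha_s$ is deep in $\alpha_t$.  If $x \in \calH(\alpha_s)$
and $i(x,x') = 0$, then $x' \in \calH(\alpha_t)$.
\end{lemma}

\begin{proof}
Realize $x$ in minimal position with $a$ so that it contains a return
arc $\beta$ of $\alpha_s$.  Lemma~\ref{Lem:Slide}, applied to the
rectangles of $\alpha_s \cup b$, lets us replace $\beta$ by any
parallel return arc.  So we may assume that $N_t(\beta)$ fills.

Realize $x'$ disjointly from $x$ and meeting $a$ as few times as
possible.  An innermost bigon between $x'$ and $a$ would miss $x$,
since $x$ forms no bigons with $a$.  We could then push $x'$ across
it.  Thus $x'$ is in minimal position with $a$.

The curve $x'$ meets $N_t(\beta)$ but misses $\beta$.  So it enters
some rectangle $Q$ of $\alpha_t \cup \beta$.  Let $\xi$ be the closure
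of a component of $x' \cap Q$.  By minimal position $\xi$ runs from
one gap to the other and meets each component of $a \cap Q$ once.
Lemma~\ref{Lem:Slide} now moves $x'$ so that it contains a side of
$Q$, which is a return arc of $\alpha_t$.  The isotopy preserves $a$,
so $x'$ remains in minimal position.
\end{proof}

\subsection{Shallow arcs}

When the hypothesis of Lemma~\ref{Lem:Nest} fails we find a shortcut.
Compare~\cite[Proposition~6.1]{GadreSchleimer}.

\begin{lemma}
\label{Lem:Close}
Suppose $\alpha_s$ is shallow in $\alpha_t$.  Then there are loops $c$
of $\alpha_t$ and $c'$ of $\alpha_s$ with $d_S(c,c') \leq 6$.
\end{lemma}

\begin{proof}
Fix a return arc $\beta$ of $\alpha_s$ so that $N = N_t(\beta)$ does
not fill.  Let $c'$ be its loop.  Let $c$ be the loop of any return
arc of $\alpha_t$ contained in $\beta$.

We first count the regions of $\alpha_t \cup \beta$ that are not
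rectangles.  Cut $S$ open along $\alpha_t$.  This gives a surface
$S^\circ$ with one boundary component and with Euler characteristic
$1-2g$.  In it, $\beta$ becomes a non-empty system of disjoint arcs.
None of these cuts off a disk, because loops are essential.  For a
region $P$, let $e(P) \geq 1$ count the occurrences of these arcs in
the boundary of $P$.  Then
\[ \sum_P \Big( \chi(P) - \frac{e(P)}{2} \Big) = 1 - 2g. \]
A term is zero when $P$ is a disk with $e(P) = 2$.  All other terms
are at most $-1/2$, so there are at most $4g-2$ of them.  A disk with
$e(P) = 2$ is a rectangle unless its boundary passes through one of at
most four points of $\bdy S^\circ$: the two ends of $\alpha_t$, and
the two points lying directly across $\alpha_t$ from the ends of
$\beta$.  Thus at most $4g+2$ regions are not rectangles.

Among the curves that are disjoint from $N$ and transverse to
$\alpha_t$, choose $y$ meeting $\alpha_t$ as few times as possible.
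We claim that each region contains at most one component of $y -
\alpha_t$.  Suppose not.  Then, inside of some region $P$, there is an
arc connecting two distinct components and having interior disjoint
from $y$.  As $P$ is not a rectangle, this arc misses $N$.  Surger $y$
along the arc.  This gives two simple closed curves disjoint from $N$,
each meeting $\alpha_t$ fewer times than $y$ does.  Their product is
homotopic to $y$, so one of them is essential.  This contradiction
proves the claim.

Since $y$ enters no rectangle, we deduce $|y \cap \alpha_t| \leq
4g+2$.  As $y$ misses $\beta$ we have $i(c,y) \leq 4g+2$.  So
Lemma~\ref{Lem:Small}(2) gives $d_S(c,y) \leq 4$.

The loop $c'$ is either $\beta$ itself, or is the union of $\beta$ and
a single gap.  One side of this gap is adjacent to a single region.
So, by the claim, $y$ crosses the gap at most twice.  Thus $i(y,c')
\leq 2$, and Lemma~\ref{Lem:Small}(1) gives $d_S(y,c') \leq 2$.
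\end{proof}

\begin{proposition}
\label{Prop:Ladder}
Suppose $a$ and $b$ have a ladder of length $m$.  Then
\[ m + 2 \leq d_S(a,b) \leq 8m + 8. \]
\end{proposition}

\begin{proof}
Let $t_0, \ldots, t_m$ be the ladder, and let $b = x_0, \ldots, x_d =
a$ be a geodesic.  By Lemma~\ref{Lem:Nest} and induction, we have $x_j
\in \calH(\alpha_{t_{m-j}})$ for all $j \leq \min(m,d)$.  So these
curves all cross $a$.  As $x_{d-1}$ does not cross $a$, we find $d - 1
> m$.

For the upper bound, set $s_j = t_{j+1} + 1$ for $j < m$ and set $s_m
= 1$.  For each $j$, Lemma~\ref{Lem:Close} gives loops $c_j$ of
$\alpha_{t_j}$ and $c'_j$ of $\alpha_{s_j}$ with $d_S(c_j, c'_j) \leq
6$.  Note that $c'_m = b$.

The interior of a return arc of $\alpha_n$ is disjoint from $a$.  So
$i(a, c_0) \leq 1$ and $d_S(a, c_0) \leq 2$.  Now suppose $j < m$.
The return arc giving $c_{j+1}$ is a union of at most two return arcs
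of $\alpha_{s_j}$.  So $c'_j$ and $c_{j+1}$ lie in the union of
$\alpha_{s_j}$ with at most three of its return arcs.  This graph has
Euler characteristic at least $-2$.  Lemma~\ref{Lem:Small}(1) gives
$d_S(c'_j, c_{j+1}) \leq 2$.  Summing along the sequence $a, c_0,
c'_0, \ldots, c_m, c'_m$ gives $d \leq 8(m+1)$.
\end{proof}

\section{Finding a ladder}

The number $n = i(a,b)$ may be exponential in the size of the input.
So we cannot list the return arcs.  Instead we handle them in parallel
families, using task (A) of Section~\ref{Sec:Algorithms}.

Fix a diagram for $a$ and $b$.  The one-skeleton cuts $b$ into
\emph{segments}.  Number these consecutively, one parallel family
after another.  Fix $t$.  The relation ``two segments share an
endpoint lying outside of $\alpha_t$'' is given by polynomially many
isometries between intervals of integers.  The classes it generates
are the return arcs of $\alpha_t$.  We name a return arc by any one of
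its segments.  By (A) we can count, in polynomial time, the segments
of a given return arc that are incident to a given side of a given
subarc of $a$.  So we can count the points of the return arc on any
subarc of $a$.  Using binary search, we can also locate its two ends.

A point of $b$ is \emph{special} for $\alpha_t$ if either
\begin{itemize}
\item
it is an endpoint of the first or last segment of a family, or
\item
it is a point of $a \cap b$ that is adjacent, along $a$, to an
endpoint of $\alpha_t$.
\end{itemize}
A return arc of $\alpha_t$ is \emph{special} if it contains a special
point.  There are polynomially many of these.

\begin{lemma}
\label{Lem:Special}
A return arc of $\alpha_t$ that is not special has a rectangle of
$\alpha_t \cup b$ on each side.  Every return arc is parallel to a
special one.
\end{lemma}

\begin{proof}
Suppose $\beta$ is not special, and choose a side of $\beta$.  Each
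segment of $\beta$ has a neighbor on that side in its own family.  The
two cobound a quadrilateral in their two-cell.  An endpoint of the
neighbor lies in $\alpha_t$ exactly when the corresponding endpoint of
the segment does.  So the neighbors join up to form a return arc, and
the quadrilaterals join up to form a rectangle.

Repeat this, always moving to the same side.  One end of the return
arc travels monotonically along $\alpha_t$.  So we eventually reach a
special return arc.
\end{proof}

Thus the remaining return arcs fall into polynomially many
\emph{bands}.  Each band is a stack of parallel arcs lying between two
special ones.  By locating the ends of the special return arcs, we
find the ends of all of the bands.

\begin{lemma}
\label{Lem:Test}
Suppose we are given $s \leq t$ and a return arc $\beta$ of
$\alpha_s$.  We can decide in polynomial time whether $N_t(\beta)$
fills.
\end{lemma}

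\begin{proof}
Compute the special return arcs and the bands of $\alpha_t$.  By
counting points of $\beta$ on subarcs of $\alpha_t$, we find which
special arcs lie in $\beta$ and how many arcs of each band lie in
$\beta$.  We also find the position of their ends in the ordered set
$\beta \cap \alpha_t$.

Consider two arcs of a band that lie in $\beta$, and that are
consecutive among such arcs.  They cobound a rectangle of $\alpha_t
\cup \beta$ unless an endpoint of $\beta$ lies strictly between their
ends.  Split the bands at these exceptional places, of which there are
at most two.  The arcs of $\beta$ now form polynomially many stacks,
and consecutive arcs in a stack cobound a rectangle.  Replace each
stack, together with its rectangles, by a single strip attached to
$\alpha_t$.  (A stack with only one arc remains an arc.)  This
describes a complex $E \subset S$, and its regular neighborhood, using
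polynomially many cells.  Note that $E$ is obtained from $\alpha_t
\cup \beta$ by adding regions that are disks.

Compute the genus of the neighborhood of $E$.  If it is less than $g$
then some region contains a curve, and $N_t(\beta)$ does not fill.  If
it equals $g$ then all regions are disks.  In that case, attaching the
missing disks gives a cell structure on $S$ of polynomial size.  We
check which of these disks are rectangles by reading off their
boundaries.  This presents $N_t(\beta)$ as a connected subcomplex, and
we compute the genus of its neighborhood.
\end{proof}

\begin{proposition}
\label{Prop:Find}
Given a diagram for curves $a$ and $b$ with $i(a,b) \geq 1$, we can
find a ladder in polynomial time.
\end{proposition}

\begin{proof}
Given $s \leq t$, apply Lemma~\ref{Lem:Test} to every special return
arc $\beta$ of $\alpha_s$.  If all of the complexes $N_t(\beta)$ fill,
report ``deep''.  By Lemma~\ref{Lem:Special} this report is correct.
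Otherwise report ``shallow'', which is correct by definition.

Start with $t_0 = n$, and suppose that we have found $t = t_j$.  If
the report for $s = 1$ is ``shallow'', set $m = j$ and stop.
Otherwise the report is ``deep'' for $s = 1$, while it is ``shallow''
for $s = t$.  Bisect, always keeping an interval whose lower end is
reported deep and whose upper end is reported shallow.  After $O(\log
n)$ tests we find $s < t$ so that $\alpha_s$ is deep in $\alpha_t$ and
$\alpha_{s+1}$ is shallow in $\alpha_t$.  Set $t_{j+1} = s$ and
continue.

The $t_j$ decrease, so the process stops, and its output is a ladder.
By Proposition~\ref{Prop:Ladder} and~\eqref{Eqn:Log}, the ladder has
length at most $2 \log_2 n$.  So the total running time is polynomial.
\end{proof}

\end{document}
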